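# Absolute continuity of self-affine measures with arbitrary overlaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\nu$ be a planar self-affine measure whose maps have no common fixed point and whose linear parts are strongly irreducible and proximal. We prove that $\nu$ is absolutely continuous, with density in $L^q$ for some $q>1$, whenever the entropy of the associated random walk exceeds the sum of the Lyapunov exponents. This threshold is sharp. No separation or Diophantine condition is assumed, exact overlaps are allowed, and there are no exceptional parameters. In particular, the attractor has positive area if there are no exact overlaps and $\sum_i|\det A_i|>1$. In every dimension $d\ge3$ we prove absolute continuity, again without separation, above an explicit larger threshold.

## 1. Informal Introduction

A planar self-affine set is covered by its $n$th level cylinders, which are the images of a disc under the $n$-fold compositions of the defining maps. If their total area grows exponentially, one expects the set to have positive area and its natural measures to have densities. The evident obstruction is that many of the compositions may coincide. We show that for irreducible, non-conformal systems in the plane there is no other obstruction.

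Our starting point is the work of Kolossváry and Simon [KS] on overlapping triangular carpets. Cylinders of such a carpet are long and thin, so two of them that cross at an angle share very little. By counting crossings among the typical cylinders of a high iterate, those authors show that transversal overlaps, if not too numerous, cause no drop of dimension. Transversality is a hypothesis in their work. Following Bárány, Rams and Simon [BRS], it can be checked on an uplifted system which records the slope of a cylinder as well as its position.

We apply this idea to absolute continuity, which is not considered in [KS]. Uniform transversality is too much to ask for here. We replace it by an inequality for the entropy of the uplift, and then prove that this inequality holds automatically.

### 1.1. Methods used for the two kinds of overlap

- **Crossing cylinders.** We count the typical cylinders which pass through a given point in a given direction. Functions with high frequencies, carried by cylinders of different directions, are almost orthogonal. This use of transversality originates with Tsujii [Ts] and Avila, Gouëzel and Tsujii [AGT]. Atypical cylinders are handled by writing the measure as an average of random measures, a device we take from Saglietti, Shmerkin and Solomyak [SSS].
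- **Almost coinciding cylinders.** These may be arbitrarily close to each other, and they are the main difficulty. Suppose that transversality fails.
  - We show that the uplifted measure is then sparse at *every* small scale.
  - Conjugation by a random word turns the difference of two close maps into a random translation with Fourier decay. A sparse measure is almost singular to such a translate of itself. Hence a sample point helps to tell close maps apart, however close they are.
  - The count of cylinders shows that a sample point cannot do so.

  The Fourier decay is obtained in Appendix A by the sum-product method of Bourgain and Dyatlov [BD] and Li [Li].

## 2. Formal Introduction

### 2.1. Non-degenerate self-affine systems

Let $d\ge2$ and consider the iterated function system (IFS)
$$\mathcal F=\{f_i(x)=A_ix+t_i\}_{i=1}^N,\qquad A_i\in GL_d(\mathbb R),\quad \|A_i\|<1,$$
with attractor $\Lambda$. Given a probability vector $p$ with positive entries, the self-affine measure $\nu$ is the unique probability measure with $\nu=\sum_ip_if_i\nu$.

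**Definition 2.1.** We call $\mathcal F$ *non-degenerate* if

1. it is *strongly irreducible*: no finite union of proper non-zero subspaces is preserved by all the $A_i$;
2. it is *proximal*: some product of the $A_i$ has a simple eigenvalue of larger modulus than all its other eigenvalues;
3. the $f_i$ have no common fixed point.

In the plane these are the assumptions of [HR], with the separation hypothesis removed.

For $w\in\Sigma_n:=\{1,\dots,N\}^n$ write $f_w=f_{w_1}\circ\dots\circ f_{w_n}$, and define $A_w$ and $p_w$ as the corresponding products. Let $\omega=\omega_1\omega_2\ldots$ be a sequence of independent letters with law $p$. Its prefix of length $n$ is $\omega|n$, and $\sigma$ is the left shift. Logarithms are to base 2. We write $H$ for Shannon entropy and $I$ for mutual information.

Let $s_1\ge\dots\ge s_d$ denote singular values. The Lyapunov exponents are the almost sure limits $\chi_j=-\lim\frac1n\log s_j(A_{\omega|n})$. The *volume contraction rate* and the *random walk entropy* are
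$$\chi:=\chi_1+\dots+\chi_d=-\sum_ip_i\log|\det A_i|,\qquad h:=\lim_{n\to\infty}\tfrac1nH(f_{\omega|n})=\inf_n\tfrac1nH(f_{\omega|n}).$$
We say that $\mathcal F$ has *no exact overlaps* if it generates a free semigroup. In that case $h=H(p)$.

### 2.2. Brief overview of earlier work

Building on Falconer [Fa], Jordan, Pollicott and Simon [JPS] proved that $\nu$ is absolutely continuous for almost all translations, provided that $\|A_i\|<1/2$ and $H(p)>\chi$. Feng and Feng [FF] obtained non-empty interior for almost all translations under stronger conditions. These theorems do not decide the question for any given system.

For individual systems, most progress concerns dimension. Bárány, Hochman and Rapaport [BHR] computed it for non-degenerate planar systems with the strong open set condition. Hochman and Rapaport [HR] weakened this to *exponential separation*, which asks that distinct maps of level $n$ be at least $c^n$ apart. Under that hypothesis they get $\dim\nu=2$ when $h\ge\chi$. This is the result closest to ours. We remove its separation hypothesis and strengthen its conclusion to absolute continuity.

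In higher dimensions, Rapaport [R1] proved $\dim\nu=d$ for exponentially separated systems of sufficiently large entropy, and Li, Pan and Zhang [LPZ] expressed the dimension in terms of the Furstenberg entropy. Li and Sahlsten [LS] proved Fourier decay for self-affine measures. Algom, Rodriguez Hertz and Wang [ARW] studied absolute continuity of their projections to lines. For random diffeomorphisms close to volume preserving ones, absolutely continuous stationary measures were obtained in [BLOR] and [BZ].

Exponential separation can fail in the absence of exact overlaps [Ba, BK2]. It was recently removed from Hochman's dimension formula on the line [Ho] by Kittle and Kogler [KK] and in [OAI]; see [R2] for diagonal self-affine sets. The proofs in [KK, OAI] rest on an inequality for sums of independent real random variables. We do not use that inequality.

### 2.3. Conditions on the overlaps

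From now on $\mathcal F$ is non-degenerate. Let $\mathsf P$ be the projective space of $\mathbb R^d$, with points represented by unit vectors. An invertible affine map $g$ with linear part $A$ acts on $\mathbb R^d\times\mathsf P$ by
$$g(x,\xi):=(g(x),A^{-T}\xi).$$
This is our uplift: $\xi$ is the normal of a hyperplane through $x$. Put $C_w:=A_w^{-T}$, so that $C_{uv}=C_uC_v$.

For each $z$, the points $f_{\omega|n}z$ converge in probability to a limit
$$Z(\omega)=(X(\omega),\xi(\omega))$$
which does not depend on $z$; see Subsection 4.2. We have $Z(\omega)=f_{\omega_1}Z(\sigma\omega)$, and $X$ has law $\nu$. Denote the law of $Z$ by $\widehat\nu$. The *Furstenberg entropies* of $\nu$ and $\widehat\nu$ are
$$h_X:=I(\omega_1;X),\qquad h_Z:=I(\omega_1;Z).$$
Thus $H(p)-h_X$ is the overlap term of the Ledrappier–Young formula used in [KS]. The chain rule gives
$$I(\omega|n;X)=nh_X,\qquad I(\omega|n;Z)=nh_Z.\tag{2.1}$$
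Since $Z$ depends on $\omega|n$ only through $f_{\omega|n}$, it follows that $h_X\le h_Z\le h$.

For an affine map $\psi(x)=Bx+t$ put $|\psi|:=\|B\|+|t|$.

**Definition 2.2.**

- The pair $(\mathcal F,p)$ is *transversal in entropy* if $h_X\ge\chi$ and $h_Z>\chi$.
- The pair *clusters* if there is $\kappa>0$ such that, for infinitely many $n$, the set $\Sigma_n$ has a partition with two properties. First, $|f_v^{-1}f_w-\mathrm{id}|\le2^{-\kappa n}$ whenever $v$ and $w$ are in the same class. Second, $H(f_{\omega|n}\mid W)\ge\kappa n$, where $W$ is the class of $\omega|n$.

No lower bound is imposed on the distances within a class.

## 3. Main results

### 3.1. The plane

**Theorem 3.1 (Absolute continuity).** *Let $\mathcal F$ be a non-degenerate IFS on $\mathbb R^2$. If $h>\chi$, then $\nu$ is absolutely continuous and its density belongs to $L^q$ for some $q>1$. If $h<\chi$, then $\nu$ is singular.*

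The second assertion is standard and shows that the threshold is sharp. We do not treat the case $h=\chi$.

**Corollary 3.2 (Positive area).** *If a non-degenerate planar IFS has no exact overlaps and $\sum_i|\det A_i|>1$, then its attractor has positive Lebesgue measure.*

**Corollary 3.3 (Stability).** *Among the non-degenerate planar pairs $(\mathcal F,p)$ with $N$ maps, those with $h>\chi$ form a relatively open set.*

These results are proved in Section 7.

### 3.2. Arbitrary dimension

The next two theorems hold for non-degenerate systems in every dimension $d\ge2$.

**Theorem 3.4 (Sufficient condition).** *If $(\mathcal F,p)$ is transversal in entropy, then $\nu$ has a density in $L^q$ for some $q>1$.*

**Theorem 3.5 (Clustering forces transversality).** *If $(\mathcal F,p)$ clusters, then it is transversal in entropy.*

They are proved in Sections 5 and 6. In Section 9 we deduce the following. Let $h_{\rm lin}:=\lim\frac1nH(A_{\omega|n})$.

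**Theorem 3.6 (Higher dimensions).** *Let $\mathcal F$ be a non-degenerate IFS on $\mathbb R^d$. If*
$$h>\chi+\min\Big\{h_{\rm lin},\ \sum_{j<k}(\chi_k-\chi_j)\Big\},$$
*then $\nu$ has a density in $L^q$ for some $q>1$.*

For $d\ge3$ our argument does not reach the threshold $\chi$ itself.

## 4. Preliminaries

### 4.1. Notation

Let $D$ and $D'$ be the closed balls of radius $1$ and $1/2$ about the origin. After conjugating by a dilation we may assume that $|t_i|<(1-\|A_i\|)/2$. Then each $f_i$ maps both balls into themselves, and $\Lambda\subset D'$. Define
$$2^{-\tau}:=\max_i\|A_i\|,\qquad 2^{L}:=\max_i\|A_i^{-1}\|,\qquad\lambda:=\chi_d\in[\tau,L].$$
For $G\subset\Sigma_n$ put $p(G):=\sum_{w\in G}p_w$. A *random word* always has this law. An event depending on $n$ holds *with high probability* if its probability tends to one. It holds *with overwhelming probability* if it fails with probability at most $2^{-cn}$, for some $c>0$ and all large $n$. We write $e(t)=e^{2\pi it}$.

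Embed $\mathsf P$ in the Euclidean space of symmetric matrices by $\xi\mapsto\xi\xi^T/\sqrt2$. The induced distance is $|\xi\wedge\xi'|$. A matrix $M$ acts on $\mathsf P$ with Lipschitz constant at most $\|M\|\|M^{-1}\|$, and
$$\operatorname{dist}(M\xi,M\xi')\le\frac{s_1(M)s_2(M)}{|M\xi|\,|M\xi'|}\operatorname{dist}(\xi,\xi').\tag{4.1}$$

If $Y$ takes values in a Euclidean space and $b\in\mathbb Z$, then $Y_b$ denotes the dyadic cube of side $2^{-b}$ containing $Y$. One discrete variable *almost determines* another if each value of the first is compatible with $O(1)$ values of the second.

### 4.2. Atypical matrix products

Being strongly irreducible and proximal is a property of the Zariski closure, which is a group [GM]. It is also preserved by transposition. So it holds for both families $\{C_i\}$ and $\{A_i^{-1}\}$.

Let $M_n$ be a product of $n$ independent matrices chosen with law $p$ from one of these two families. Its top Lyapunov exponent is $\lambda$, and this exponent is simple [BQ]. Fix
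$$0<\Delta<\min\{1,L,\chi_d-\chi_{d-1}\}.$$
We use the classical large deviation estimates of Le Page and Guivarc'h.

**Lemma 4.1** ([BQ, Chapters 13 and 14]). *For every $\varepsilon>0$, the following hold with overwhelming probability, uniformly in the unit vectors $\mathbf a,\mathbf b$:*
$$2^{(\lambda-\varepsilon)n}\le\|M_n\|\le2^{(\lambda+\varepsilon)n},\qquad s_2(M_n)\le2^{-\Delta n}\|M_n\|,\qquad|\langle\mathbf a,M_n\mathbf b\rangle|\ge2^{-\varepsilon n}\|M_n\|.$$

It follows that for some $\alpha\in(0,1)$, uniformly in $n,\mathbf a,\mathbf b$,
$$\mathbb P\big(|\langle\mathbf a,M_n\mathbf b\rangle|\le\rho\|M_n\|\big)=O(\rho^\alpha)\qquad\text{for }\rho\ge2^{-n}.\tag{4.2}$$
Indeed, the last estimate of the lemma, applied to the leftmost $\lfloor\log(1/\rho)\rfloor$ factors, gives such a bound for the ratio $|\langle\mathbf a,M_n\mathbf b\rangle|/|M_n\mathbf b|$. Its transpose, applied to the coordinate vectors, gives such a bound for $|M_n\mathbf b|/\|M_n\|$. Now combine the two.

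By (4.1), Lemma 4.1 and (4.2), the directions $C_{\omega|n}\xi_0$ converge in probability to a limit $\xi(\omega)$ independent of $\xi_0$. Letting $n\to\infty$ in (4.2) gives $\mathbb P(|\langle\mathbf a,\xi\rangle|\le\rho)=O(\rho^\alpha)$. Hence
$$H(\xi_b)\ge\alpha b-O(1).\tag{4.3}$$

### 4.3. Two planar results

The next theorem is used only in Section 7. Neither part assumes any separation.

**Theorem 4.2.** *Let $\mathcal F$ be a non-degenerate IFS on $\mathbb R^2$.*

1. (Bárány and Käenmäki [BK1]; see [HR, Theorem 1.2].) *There are $\gamma_1,\gamma_2\in[0,1]$ with $\dim\nu=\gamma_1+\gamma_2$ and $h_X=\gamma_1\chi_1+\gamma_2\chi_2$.*
2. (Hochman and Rapaport [HR, Theorem 1.5].) *If $\dim\nu<2$, then the limiting direction $\xi(\omega)^\perp$ of the major axes of the ellipses $A_{\omega|n}D$ is almost surely a measurable function of $X(\omega)$.*

## 5. Proof of Theorem 3.4

### 5.1. Counting intersections

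For $\eta>0$ and $w\in\Sigma_n$ let
$$U_w:=D\times\{\xi\in\mathsf P:\ |C_w\xi|\ge2^{-\eta n}\|C_w\|\}.$$
We regard $f_w(U_w)$ as the uplifted cylinder of $w$.

**Lemma 5.1.** *For every $\varepsilon>0$ there are $\eta\in(0,1)$ and sets $G_n\subset\Sigma_n$ with $p(G_n)\to1$, such that $|\det A_w|\ge2^{-n(\chi+\varepsilon)}$ on $G_n$ and, for all $x$ and $z$,*
$$p\{w\in G_n:\ x\in f_w(D)\}\le2^{-n(h_X-\varepsilon)},\tag{5.1}$$
$$p\{w\in G_n:\ z\in f_w(U_w)\}\le2^{-n(h_Z-\varepsilon)}.\tag{5.2}$$

*Proof.* The determinant bound holds with high probability. We prove (5.2). The same proof without the direction coordinate gives (5.1), and we intersect the resulting sets.

The conditional probabilities $\pi_i(z)=\mathbb P(\omega_1=i\mid Z=z)$ satisfy $\mathbb E\log(\pi_{\omega_1}(Z)/p_{\omega_1})=h_Z$. Mix them with a small multiple of $p$ and approximate in $L^1(\widehat\nu)$. This gives continuous functions on $\mathbb R^d\times\mathsf P$, again denoted $\pi_i$, which are bounded away from zero, sum to one, and satisfy
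$$\mathbb E\log\frac{\pi_{\omega_1}(Z)}{p_{\omega_1}}>h_Z-\frac\varepsilon2.$$
For $w\in\Sigma_n$ define
$$\pi_w(z):=\prod_{k=1}^n\pi_{w_k}\big(f_{w|k-1}^{-1}z\big),\qquad S_w(y):=\log\frac{\pi_w(f_wy)}{p_w}=\sum_{k=1}^n\log\frac{\pi_{w_k}(f_{w_k\dots w_n}y)}{p_{w_k}}.$$
Summing over the last letter first shows that $\sum_w\pi_w(z)=1$ for every $z$. So it suffices to arrange that $S_w\ge n(h_Z-\varepsilon)$ on $U_w$ for every $w\in G_n$.

For large $n$, let $G_n$ consist of the words $w$ such that

1. $\|C_w\|\ge2^{-\eta n}\|C_u\|\|C_v\|$ whenever $w=uv$;
2. $s_2(C_v)\le2^{-\Delta|v|}\|C_v\|$ for every suffix $v$ with $|v|\ge\eta n$;
3. $S_w(y_w)\ge n(h_Z-\varepsilon/2)$ for some $y_w\in U_w$.

The first two properties hold with high probability by Lemma 4.1 and a union bound. So does the third: for $w=\omega|n$ take $y_w=Z(\sigma^n\omega)$, and use Birkhoff's theorem and (4.2).

Let $w=uv\in G_n$ and $y=(x,\xi)\in U_w$. Then $|C_v\xi|\ge|C_w\xi|/\|C_u\|\ge2^{-2\eta n}\|C_v\|$, and the same holds for the direction of $y_w$. Suppose that $|v|\ge5\eta n/\Delta$. By (4.1), the directions of $f_vy$ and $f_vy_w$ are within $2^{-\eta n}$ of each other. Their positions are within $2^{1-\tau|v|}$. The functions $\log\pi_i$ are bounded and uniformly continuous on $D\times\mathsf P$, so
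$$|S_w(y)-S_w(y_w)|\le O(\eta n)+o(n),$$
with an implied constant independent of $\eta$. Choosing $\eta$ small completes the proof. ∎

### 5.2. Almost orthogonality

Let $T_wg:=|\det A_w|^{-1}g\circ f_w^{-1}$ be the action of $f_w$ on densities. Then $\|T_wg\|_2^2=|\det A_w|^{-1}\|g\|_2^2$.

**Proposition 5.2.** *Assume transversality in entropy. There are $\varepsilon>0$ and sets $G_n\subset\Sigma_n$ with $p(G_n)\to1$ such that, for every large $n$ and some constant $B_n$,*
$$\Big\|\sum_{w\in G_n}p_wT_wg\Big\|_2\le2^{-\varepsilon n/3}\|g\|_2+B_n\|g\|_1\qquad\text{for all }g\in L^2(D').$$

*Proof.* Let $\delta:=(h_Z-\chi)/3$. Apply Lemma 5.1 with $\delta$ to obtain $\eta$ and (5.2). Apply it again with $\varepsilon:=\min\{\delta,\alpha\eta/3\}$ to obtain (5.1) and the determinant bound. Let $G_n$ be the intersection of the two sets. All sums below run over $G_n$.

Choose a smooth $\varphi$ with $1_{D'}\le\varphi\le1_D$. Choose smooth functions $\psi_w:\mathsf P\to[0,1]$ which vanish where $|C_w\xi|<2^{-\eta n}\|C_w\|$ and equal one where $|C_w\xi|\ge2^{1-\eta n}\|C_w\|$. Let $\Psi_w$ be the Fourier multiplier whose symbol is $\psi_w$, extended homogeneously of degree zero. Since $g=\varphi g$,
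$$\sum p_wT_wg=\underbrace{\sum p_wT_w\big(\varphi\,(1-\Psi_w)g\big)}_{=:P'g}+\underbrace{\sum p_wT_w\big(\varphi\,\Psi_wg\big)}_{=:P''g}.$$

*The operator $P'$.* Its $w$th term is supported on $f_w(D)$. Apply the Cauchy–Schwarz inequality at each point together with (5.1), and then use Plancherel's theorem and (4.2):
$$\|P'g\|_2^2\le2^{-n(\chi-\varepsilon)}2^{n(\chi+\varepsilon)}\sum p_w\|(1-\Psi_w)g\|_2^2=O(2^{(2\varepsilon-\alpha\eta)n})\|g\|_2^2=O(2^{-\varepsilon n})\|g\|_2^2.$$

*The operator $P''$.* Put $R_w:=T_w\varphi\Psi_wT_w^{-1}$ and $S:=\sum p_wR_wR_w^*$. For $v=P''g$ we have
$$\|v\|_2^2=\sum p_w\langle T_wg,R_w^*v\rangle\le2^{n(\chi+\varepsilon)/2}\|g\|_2\,\langle Sv,v\rangle^{1/2}.\tag{5.3}$$
The operator $R_w$ is the multiplier with symbol $\psi_w\circ C_w^{-1}$, followed by multiplication by $\varphi\circ f_w^{-1}$. Thus, up to a compact operator, $S$ is a compactly supported classical pseudodifferential operator of order zero. Its principal symbol is
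$$\sum p_w\,(\varphi\otimes\psi_w)^2\circ f_w^{-1},$$
which is at most $2^{-n(\chi+2\delta)}$ by (5.2). The norm of such an operator modulo compact operators is the supremum of the modulus of its principal symbol [KN]. If $\|g_j\|_2=1$ and $g_j\to0$ weakly, then $P''g_j\to0$ weakly, and (5.3) gives
$$\limsup_j\|P''g_j\|_2\le2^{-n(2\delta-\varepsilon)/2}\le2^{-\varepsilon n/2}.$$

Hence, for large $n$, every such sequence satisfies $\limsup_j\|(P'+P'')g_j\|_2<2^{-\varepsilon n/3}$. If no constant $B_n$ worked, there would be unit vectors $g_j\in L^2(D')$ with $\|(P'+P'')g_j\|_2>2^{-\varepsilon n/3}+j\|g_j\|_1$. Then $\|g_j\|_1\to0$, so $g_j\to0$ weakly, a contradiction. ∎

### 5.3. Conclusion of the proof

Put $t:=1-p(G_n)$ and
$$Q_0:=\frac1{1-t}\sum_{w\in G_n}p_wT_w,\qquad Q_1:=\frac1t\sum_{w\in\Sigma_n\setminus G_n}p_wT_w,$$
omitting $Q_1$ if $t=0$. Both operators preserve the probability densities on $D'$. Fix $n$ so large that $t\,dL/2<(1-t)\varepsilon/4$ and, for some $B$ and all such densities $g\in L^2$,
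$$\|Q_0g\|_2\le2^{-\varepsilon n/4}\|g\|_2+B,\qquad\|Q_1g\|_2\le2^{dLn/2}\|g\|_2.$$
Differentiating at $\theta=0$ shows that, for some small $\theta\in(0,1)$,
$$\rho:=(1-t)2^{-\theta\varepsilon n/4}+t\,2^{\theta dLn/2}<1.$$

Let $g_0$ be the uniform density on $D'$. Obtain $g_k$ from $g_{k-1}$ by applying $Q_0$ with probability $1-t$ and $Q_1$ with probability $t$, independently at each step. Then
$$\mathbb E\|g_k\|_2^\theta\le\rho\,\mathbb E\|g_{k-1}\|_2^\theta+B^\theta,$$
so these expectations are bounded. Define $q>1$ by $1/q=1-\theta/2$. Hölder's inequality gives $\|g_k\|_q\le\|g_k\|_2^\theta$. The functions
$$\mathbb Eg_k=\sum_{w\in\Sigma_{nk}}p_wT_wg_0$$
are therefore bounded in $L^q$. They converge weakly to $\nu$ as measures, so $\nu$ has a density in $L^q$. ∎

## 6. Proof of Theorem 3.5

The theorem follows from two propositions. The first says that $\widehat\nu$ is sparse at every scale when transversality fails.

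**Proposition 6.1.** *If $(\mathcal F,p)$ is not transversal in entropy, then there are $c_0\in(0,1)$ and $m_0$ such that*
$$H(X_b\mid X_{b-m},\xi_b)\le(d-c_0)m\qquad\text{for all }b\ge m\ge m_0.\tag{6.1}$$

The second says that a sparse measure detects small perturbations. For an affine map $\gamma$ and a word $u$, write $\gamma^u:=f_u^{-1}\gamma f_u$.

**Proposition 6.2.** *Assume (6.1). There are $c>0$ and $c'\in(0,L)$ such that the following holds for all large $\ell$, with $K:=\lfloor2^{c'\ell}\rfloor$. Let $\gamma$ be a random affine map with $|\gamma-\mathrm{id}|\le2^{-4L\ell}$, each of whose values has probability at least $1/K$. Let $u\in\Sigma_{2\ell}$ be a random word and let $Z'$ have law $\widehat\nu$, with $\gamma,u,Z'$ independent. Then*
$$I(\gamma;\gamma^uZ'\mid u)\ge c\,H(\gamma).$$

### 6.1. The proof of Theorem 3.5 assuming Propositions 6.1 and 6.2

Suppose that the pair clusters but is not transversal in entropy. Take a large $n$ as in Definition 2.2, and set $\ell:=\lfloor\kappa n/(4L)\rfloor$ and $n':=n+2\ell$. Write $\omega|n'=wu$ with $|w|=n$, and put $Z':=Z(\sigma^{n'}\omega)$. Let $W$ be the class of $w$. We estimate
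$$J:=I(w;Z\mid W,u)$$
in two ways.

*Lower bound.* Condition on $W$ and fix $v\in W$. Then $f_{vu}^{-1}Z=\gamma^uZ'$, where $\gamma=f_v^{-1}f_w$. Let $\theta_W$ be the conditional law of $\gamma$. Thus $J$ is the average over $W$ of $I(\gamma;\gamma^uZ'\mid u)$ with $\gamma\sim\theta_W$.

The law $\theta_W$ is the mean of the empirical measure of $K$ independent samples from it. Mutual information is concave in the law of the input, and Proposition 6.2 applies to each empirical measure. Hence $J$ is at least $c$ times the expected entropy of the empirical measure.

The variable $-\log\theta_W(\gamma)$ has mean at least $\kappa n$ and is at most $n\log(1/\min_ip_i)$. So with probability bounded below, a sample has $\theta_W$-mass at most $2^{-\kappa n/2}$. Since $K\le2^{\kappa n/4}$, such a sample differs from all the others with probability at least $1/2$. It then contributes $K^{-1}\log K$ to the entropy. As $\log K$ is comparable to $n$, we obtain
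$$J\ge c''n\tag{6.2}$$
for a constant $c''>0$.

*Upper bound.* By (2.1), $J=n'h_Z-I(W,u;Z)$. Fix $\varepsilon>0$ and take $G_{n'}$ from Lemma 5.1. Consider the following randomized test of a triple $(W,u,z)$. Choose $v$ according to $p$ conditioned on $W$, and accept if
$$vu\in G_{n'}\quad\text{and}\quad z\in f_{vu}(U_{vu}).$$
Note that $vu$ is a random word of length $n'$. If $z$ is independent of $(W,u)$, then by (5.2) the test accepts with probability at most $2^{-n'(h_Z-\varepsilon)}$.

Now let $z=Z$. Again $f_{vu}^{-1}Z=\gamma^uZ'$ with $\gamma=f_v^{-1}f_w$, and
$$|\gamma^u-\mathrm{id}|\le2\cdot2^{2L\ell}\,2^{-\kappa n}\le2^{1-\kappa n/2}.$$
The point $Z'=(X',\xi')$ is independent of $vu$. We have $X'\in D'$, and by (4.2) we have $|C_{vu}\xi'|\ge\|C_{vu}\|/n$ with high probability. Hence $\gamma^uZ'\in U_{vu}$ with high probability, and the test accepts with probability $1-o(1)$.

Mutual information is the relative entropy of the joint law with respect to the product law. The data processing inequality, applied to the test, gives
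$$I(W,u;Z)\ge(1-o(1))\,n'(h_Z-\varepsilon)-1.$$
So $J\le\varepsilon n'+o(n)$. For small $\varepsilon$ this contradicts (6.2). ∎

### 6.2. Proof of Proposition 6.1

We first show that the direction depends on the position in a rough way.

**Lemma 6.3.** *If $h_X\ge\chi$, then $\liminf_{b\to\infty}\frac1bH(\xi_b\mid X_b)>0$.*

*Proof. Step 1.* We claim that
$$H(X_b)\ge db-o(b).\tag{6.3}$$
Let $n=\lceil b/\tau\rceil$ and let $Q$ be a cube of side $2^{-b}$. Every cylinder $f_w(D)$ of level $n$ which meets $Q$ lies in $5Q$. Integrating (5.1) over $5Q$ and using the determinant bound gives
$$\mathbb P(X\in Q,\ \omega|n\in G_n)=O(2^{-db+2\varepsilon n}).$$
Since $p(G_n)\to1$ and $\varepsilon$ is arbitrary, (6.3) follows.

*Step 2.* Now put $\varepsilon:=\tau/(4\lambda)$, $n:=\lceil(1+\varepsilon)b/\lambda\rceil$ and $a:=\lfloor2\varepsilon b\rfloor$. Call $w\in\Sigma_n$ *typical* if $2^b\le\|A_w^{-1}\|\le2^{(1+2\varepsilon)b}$. This holds with high probability. Let $e_w$ be a unit vector most contracted by $A_w$, and let $\mathrm{proj}_w$ be the orthogonal projection onto $e_w^\perp$.

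For typical $w$ we have $\|A_w\|\|A_w^{-1}\|\le2^{b-a}$, so $(C_w\xi)_b$ almost determines $\xi_a$. Also $|A_we_w|\le2^{-b}$, so $(\mathrm{proj}_wX)_b$ almost determines $(f_wX)_b$. Conditioning on $\omega|n$ gives
$$H(\xi_b\mid X_b)\ge\sum_{w\text{ typical}}p_w\,H\big(\xi_a\mid(\mathrm{proj}_wX)_b\big)-O(1).\tag{6.4}$$

For every unit vector $\mathbf a$ we have $|C_w\mathbf a|\le\|C_w\|\,|\langle\mathbf a,e_w\rangle|+s_2(C_w)$. By Lemma 4.1 and (4.2),
$$p\{w:|\langle\mathbf a,e_w\rangle|\le\rho\}=O(\rho^\alpha)+o(1),$$
uniformly in $\mathbf a$. Choose $d$ independent random words. With probability at least $1/2$, all of them are typical and their vectors $e_1,\dots,e_d$ have determinant bounded away from zero by a fixed constant.

*Step 3.* Fix such a basis. Let $V_j$ be the dyadic interval of length $2^{-b}$ containing the $j$th coordinate of $X$ in this basis. Let $V=(V_1,\dots,V_d)$, and let $V_{-j}$ be $V$ with $V_j$ omitted. Then $V_{-j}$ almost determines the projection of $X$ along $e_j$ at scale $2^{-b}$. By (6.3), $H(V_j\mid V_{-j})\ge b-o(b)$. The chain rule gives
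$$H(\xi_a\mid V_{-j})=H(\xi_a\mid V)+H(V_j\mid V_{-j})-H(V_j\mid\xi_a,V_{-j})$$
and
$$\sum_jH(V_j\mid\xi_a,V_{-j})\le H(V\mid\xi_a)\le db+O(1)-I(V;\xi_a).$$
Summing over $j$ and using (4.3),
$$\sum_jH(\xi_a\mid V_{-j})\ge H(\xi_a\mid V)+I(V;\xi_a)-o(b)=H(\xi_a)-o(b)\ge\alpha a-o(b).$$
Averaging over the $d$ words shows that the right-hand side of (6.4) is at least $\alpha a/(2d)-o(b)$. ∎

*Proof of Proposition 6.1.* Put
$$\mathcal D:=dm-H(X_b\mid X_{b-m},\xi_b),\qquad k:=\lfloor m/L\rfloor.$$
We must bound $\mathcal D$ below by a positive multiple of $k$. All error terms below are uniform in $b\ge m$.

For $w\in\Sigma_k$ write $X^w:=(f_wX)_b$. It is almost determined by $X_b$. The image under $f_w$ of a cube of side $2^{m-b}$ is a convex set containing a ball of diameter $2^{-b}$. It therefore meets $O(2^{dm}|\det A_w|)$ dyadic cubes of side $2^{-b}$, and
$$H(X^w\mid X_{b-m})\le dm+\log|\det A_w|+O(1).$$
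Consequently, for every $a\le b$,
$$\begin{aligned}H(X_b,\xi_a)-H(X^w,\xi_a)&\ge H(X_b\mid X^w,X_{b-m},\xi_b)-O(1)\\&\ge-\log|\det A_w|-\mathcal D-O(1).\end{aligned}\tag{6.5}$$
The same holds with $\xi_a$ deleted from the left-hand side.

*Case $h_X<\chi$.* By (2.1) and (6.5),
$$kh_X\ge I(\omega|k;X_b)=H(X_b)-\sum_wp_wH(X^w)\ge k\chi-\mathcal D-O(1).$$
So $\mathcal D\ge k(\chi-h_X)-O(1)$, as required.

*Case $h_X\ge\chi\ge h_Z$.* Let $j:=\lfloor\Delta k/2\rfloor$. Uniformly in $a$,
$$\sum_wp_w\,H\big((C_w\xi)_a\mid\xi_{a-j}\big)=o(k).\tag{6.6}$$
Indeed, with high probability $s_2(C_w)\le2^{-\Delta k}\|C_w\|$ and $|C_w\xi|\ge2^{-\Delta k/4}\|C_w\|$. On this event $\xi_{a-j}$ almost determines $(C_w\xi)_a$, by (4.1). Off the event it leaves $2^{O(k)}$ possibilities.

We also have
$$H(X^w,\xi_a)-H(X^w,\xi_{a-j})\ge H(\xi_a\mid\xi_{a-j},X_b)-O(1).$$
Combining this with (6.5) and (6.6),
$$\begin{aligned}kh_Z\ge I(\omega|k;X_b,\xi_a)&=H(X_b,\xi_a)-\sum_wp_wH\big(X^w,(C_w\xi)_a\big)\\&\ge k\chi-\mathcal D+H(\xi_a\mid\xi_{a-j},X_b)-o(k).\end{aligned}$$
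Thus $\mathcal D\ge H(\xi_a\mid\xi_{a-j},X_b)-o(k)$ for every $a\le b$.

Let $a$ run through the positive terms of $b,b-j,b-2j,\dots$. There are at most $2b/j$ of them, and the conditional entropies sum to at least $H(\xi_b\mid X_b)-O(1)$. By Lemma 6.3, one of them is at least a fixed positive multiple of $j$. This completes the proof. ∎

### 6.3. Proof of Proposition 6.2

For an affine map $\psi$ and a word $w$ of length $n$, put $\psi_w:=A_w^{-1}\psi\circ f_w$. Then $(\mathrm{id}+\psi)^w=\mathrm{id}+\psi_w$ and $(\psi_u)_v=\psi_{uv}$. Moreover,
$$|\psi_w(0)|\le\|A_w^{-1}\|\,|\psi|,\qquad|\psi_w-\psi_w(0)|\le2^{-\tau n}\|A_w^{-1}\|\,|\psi|.\tag{6.7}$$
The next lemma shows that the constant term usually dominates.

**Lemma 6.4.** *For every $\varepsilon>0$ and uniformly in $\psi\ne0$, a random $w\in\Sigma_n$ satisfies $|\psi_w(0)|\ge2^{(\lambda-\varepsilon)n}|\psi|$ with overwhelming probability.*

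*Proof.* Let $\mathcal G$ be the Zariski closure of the group generated by $\mathcal F$. The translations in $\mathcal G$ form a linear subspace invariant under the $A_i$, so they are either all translations or only the trivial one. In the second case $\mathcal G$ embeds in $GL_d(\mathbb R)$ as an irreducible group, and is therefore reductive. Its standard representation on $\mathbb R^{d+1}$ then has an invariant complement to $\mathbb R^d\times\{0\}$. This gives a common fixed point, which is excluded. So $\mathcal G$ contains all translations.

Let $\mathcal V$ be the linear space of those $\psi$ for which $\limsup\frac1n\log|\psi_{\omega|n}|<\lambda$ almost surely. It is invariant under each map $\psi\mapsto\psi_i$, hence under the corresponding action of $\mathcal G$. By Lemma 4.1 it contains no non-zero constant. If $\psi\in\mathcal V$, then the constant $\psi(\cdot+t)-\psi$ lies in $\mathcal V$ for every $t$. So $\psi$ is constant, and $\mathcal V=\{0\}$.

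The argument of Furstenberg and Kifer [FK] now gives
$$\liminf_{k\to\infty}\ \inf_{|\psi|=1}\tfrac1k\,\mathbb E\log|\psi_{\omega|k}|\ge\lambda.$$
Otherwise, Cesàro averages would produce a stationary measure on the unit sphere with mean logarithmic expansion less than $\lambda$. Birkhoff's theorem, applied to an ergodic component, would then produce a non-zero element of $\mathcal V$.

Fix a large $k$ and apply Azuma's inequality to successive blocks of $k$ letters. This gives $|\psi_w|\ge2^{(\lambda-\varepsilon/2)n}|\psi|$ with overwhelming probability. We may assume $\varepsilon<\tau$. Then the linear part of $\psi_w$ is exponentially smaller, by (6.7) and Lemma 4.1. ∎

The *Hellinger affinity* of two finite measures is $\mathcal A(P,Q):=\int\sqrt{dP\,dQ}$. It is subadditive in each argument, and it is unchanged when the same bijection is applied to both measures. For any partition into cells $R$ it is at most $\sum_R\sqrt{P(R)Q(R)}$.

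**Lemma 6.5.** *Assume (6.1). There are $c_1>0$ and $c_2\in(0,L)$ such that the following holds for all large $\ell$. For every $0<r\le2^{-3L\ell}$ there is a set $E$ with $\widehat\nu(E)\ge c_1$ such that*
$$\sum_{u\in\Sigma_{2\ell}}p_u\,\mathcal A\big(\gamma^u(\widehat\nu|_E),\widehat\nu\big)\le2^{-c_2\ell}$$
*for every affine $\gamma$ with $2^{-c_2\ell}r\le|\gamma-\mathrm{id}|\le2^{c_2\ell}r$.*

The bound does not deteriorate as $r\to0$. This is why no separation is needed.

*Proof.* Let $\beta_0$ be the constant of Proposition A.1. Fix $\beta>0$ with $4\beta<\min\{\tau,\beta_0\}$, and put
$$\varepsilon:=\beta/4,\qquad m:=\lfloor\beta\ell\rfloor,\qquad b:=\lceil-\log r-2\lambda\ell\rceil+3m\ \ge m.$$

*The set $E$.* Index the values of $(X_b,\xi_b)$ by cells $(x,y)$, where $x\in\mathbb Z^d$. Let $E$ be the union of the cells whose conditional probability, given the corresponding value of $(X_{b-m},\xi_b)$, is at least $2^{-(d-c_0/2)m}$. By (6.1) and Markov's inequality, $\widehat\nu(E)\ge c_1:=c_0/(2d)$.

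Let $F_y(x)$ be the square root of the $\widehat\nu$-measure of the cell $(x,y)$, and let $F_y^E$ be its restriction to the cells of $E$. Then $\sum_y\|F_y\|_2^2=1$. In every cube of side $2^m$ in $\mathbb Z^d$, the support of $F^E_y$ has density $O(2^{-c_0m/2})$.

Let $\phi$ be the uniform probability on $\{1,\dots,2^{m-1}\}^d$. The Cauchy–Schwarz inequality gives $(\phi*F_y^E)^2\le O(2^{-c_0m/2})\,\phi*F_y^2$. Also $|\widehat\phi(\zeta)|\ge(2/\pi)^d$ for $|\zeta|\le2^{-m}$. By Parseval's ident,
$$\int_{|\zeta|\le2^{-m}}|\widehat{F_y^E}(\zeta)|^2\,d\zeta=O(2^{-c_0m/2})\,\|F_y\|_2^2.\tag{6.8}$$

*Reduction to translations.* Suppose that $\psi:=\gamma-\mathrm{id}$ satisfies $2^{-\varepsilon\ell}r\le|\psi|\le2^{\varepsilon\ell}r$. Split $u=u'u''$ into two words of length $\ell$, and set
$$t_u:=A_{u''}^{-1}\psi_{u'}(0).$$
Call $u''$ *good* if $\|A_{u''}^{-1}\|\le2^{(\lambda+\varepsilon)\ell}$. Call $u'$ good if it satisfies the same bound and also $|\psi_{u'}(0)|\ge2^{(\lambda-\varepsilon)\ell}|\psi|$. Both words are good with overwhelming probability. The affinity is at most one, so the other words make an exponentially small contribution.

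For good words, (6.7) and the inequality $3\varepsilon+3\beta<\tau$ give
$$|\psi_u-t_u|\le2r\,2^{(2\lambda+3\varepsilon-\tau)\ell}\le2^{-b}.$$
So on $D\times\mathsf P$, the map $\gamma^u$ differs from the translation by $t_u$ by $O(2^{-b})$, in both position and direction.

Write $y\sim y'$ if the two direction cells are within this distance. Each $y$ has $O(1)$ such neighbours. Take a Schwartz function $\Theta\ge0$ which is at least one on a sufficiently large fixed ball, with $\widehat\Theta$ supported in the ball of radius $1/2$. For good words,
$$\begin{aligned}\mathcal A\big(\gamma^u(\widehat\nu|_E),\widehat\nu\big)&\le\sum_{y\sim y'}\sum_{x,x'}F^E_y(x)F_{y'}(x')\,\Theta(x'-x-2^bt_u)\\&=\sum_{y\sim y'}\int\widehat\Theta(\zeta)\,\widehat{F^E_y}(\zeta)\,\overline{\widehat{F_{y'}}(\zeta)}\;e(-2^b\langle\zeta,t_u\rangle)\,d\zeta.\end{aligned}\tag{6.9}$$

*Averaging.* Fix a good $u'$. The right-hand side of (6.9) is non-negative for every $u''$, so we may average it over all $u''$.

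By (6.8) and the Cauchy–Schwarz inequality, the region $|\zeta|\le2^{-m}$ contributes $O(2^{-c_0m/4})$. For $2^{-m}\le|\zeta|\le1/2$ and large $\ell$ we have
$$2^{\beta\ell}\le2^{2m-2\varepsilon\ell}\le2^b|\zeta|\,|\psi_{u'}(0)|\,2^{\lambda\ell}\le2^{3m+2\varepsilon\ell}\le2^{\beta_0\ell}.$$
Proposition A.1 shows that the average of $e(-2^b\langle\zeta,t_u\rangle)$ over $u''$ is exponentially small in $\ell$, uniformly in this region. By Cauchy–Schwarz and Parseval, so is the contribution of the region.

The total is at most $2^{-c_3\ell}$, where $c_3>0$ does not depend on $r$ or $\gamma$. Take $c_2:=\min\{c_3,\varepsilon\}$. ∎

*Proof of Proposition 6.2.* Take $c':=c_2/4$ and $c:=c_1/20$. We use induction on the number of values of $\gamma$, which is at most $K$. There is nothing to prove for a single value.

Let $r>0$ be the diameter of the set of values, so $r\le2^{-3L\ell}$. The distances from one endpoint of a diameter leave a gap of length at least $r/K$ in $[0,r]$. So the values split into two non-empty sets $\Gamma_0,\Gamma_1$ at distance at least $r/K$. Label them so that
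$$t:=\mathbb P(\gamma\in\Gamma_1)\in[1/K,1/2],$$
and let $Y$ be the indicator of $\gamma\in\Gamma_1$. We claim that
$$I(Y;\gamma^uZ'\mid u)\ge c\,H(Y).\tag{6.10}$$

For $\gamma_0\in\Gamma_0$ and $\gamma_1\in\Gamma_1$ we have $r/(2K)\le|\gamma_0^{-1}\gamma_1-\mathrm{id}|\le2r$. Let $E$ be the set given by Lemma 6.5 for $r$. Then
$$\mathbb E_u\,\mathcal A\big(\gamma_1^u(\widehat\nu|_E),\gamma_0^u\widehat\nu\big)\le K^{-4}.$$
Let $P_u$ and $Q_u$ be the laws of $\gamma^uZ'$ given $Y=1$ and $Y=0$, respectively. Let $P_u'\le P_u$ be the part coming from the event $Z'\in E$. Its mass is at least $c_1$. Subadditivity gives $\mathbb E_u\mathcal A(P_u',Q_u)\le K^{-2}$. So with probability at least $1/2$, the word $u$ satisfies $\mathcal A(P'_u,Q_u)\le2K^{-2}$.

Fix such a word, and let $T$ be the set on which $dP'_u\ge dQ_u$. Both $Q_u(T)$ and $P_u'(T^c)$ are at most the affinity. Hence, for large $\ell$,
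$$P_u(T)\ge c_1/2,\qquad Q_u(T)\le2K^{-2}.$$
The event $\gamma^uZ'\in T$ has probability at least $tc_1/2$. Given this event, $Y=1$ has probability at least $1-4/(c_1K)\ge0.9$. The relative entropy of this conditional law of $Y$, with respect to the law of $Y$, is at least
$$0.9\log(1/t)-0.5\ge0.4\log(1/t).$$
Since $H(Y)\le2t\log(1/t)$, for this word we get
$$I(Y;\gamma^uZ')\ge0.2\,c_1t\log(1/t)\ge c_1H(Y)/10.$$
Averaging over $u$ proves (6.10).

The two conditional laws of $\gamma$ given $Y$ again satisfy the hypotheses. By the chain rule and induction,
$$I(\gamma;\gamma^uZ'\mid u)=I(Y;\gamma^uZ'\mid u)+I(\gamma;\gamma^uZ'\mid u,Y)\ge cH(Y)+cH(\gamma\mid Y)=cH(\gamma).\qquad∎$$

## 7. Proof of the results in the plane

Fix a left-invariant Riemannian metric on the affine group, with its two components at infinite distance. Given $\kappa>0$ and $n$, choose a maximal $c2^{-\kappa n}$-separated subset. Assign to each map $f_w$, $w\in\Sigma_n$, a nearest point of this subset. We call the resulting partition of $\Sigma_n$ the *net partition*. For a small fixed $c>0$ it has the first property required for clustering in Definition 2.2. The class $W$ is a function of $f_{\omega|n}$, so
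$$H(f_{\omega|n}\mid W)\ge nh-H(W).\tag{7.1}$$

**Lemma 7.1.** *If $d=2$ and $h>h_Z$, then $(\mathcal F,p)$ clusters.*

*Proof.* Write $w=\omega|n$ and $Z(\sigma^n\omega)=(X',\xi')$. Let $O_\xi$ be an orthogonal matrix, chosen measurably, whose second column represents $\xi$. The map
$$g_Z(x):=X+O_\xi\operatorname{diag}(2^{-n\chi_1},2^{-n\chi_2})\,x$$
depends only on $Z$ and $n$. We have $g_Z^{-1}f_w(x)=B(x-X')$, where
$$B=\operatorname{diag}(2^{n\chi_1},2^{n\chi_2})\,O_\xi^TA_w.$$
The first row of $B$ has norm at most $2^{n\chi_1}\|A_w\|$. The second has norm $2^{n\chi_2}|A_w^T\xi|=2^{n\chi_2}/|C_w\xi'|$. With high probability both norms are at most $2^{\kappa n}$, and $|\det B|\ge2^{-\kappa n}$.

On this event $\|B\|$ and $\|B^{-1}\|$ are $2^{O(\kappa n)}$. So $g_Z^{-1}f_w$ lies within distance $O(\kappa n)$ of the identity or of a fixed reflection. Volume in the group grows at most exponentially, so $Z$ leaves only $2^{O(\kappa n)}$ possibilities for $W$. Off the event there are at most $N^n$ possibilities. Therefore
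$$H(W)=I(W;Z)+H(W\mid Z)\le nh_Z+O(\kappa n)+o(n),$$
with an implied constant independent of $\kappa$. For small $\kappa$ and large $n$, (7.1) gives $H(f_{\omega|n}\mid W)\ge\kappa n$. ∎

*Proof of Theorem 3.1.* Let $h>\chi$. By Theorem 3.4 it suffices to prove transversality in entropy.

If $h>h_Z$, this follows from Lemma 7.1 and Theorem 3.5. Otherwise $h_Z=h>\chi$. If we had $h_X<\chi$, then Theorem 4.2 would give $\dim\nu<2$, so $\xi$ would be a function of $X$. That would give $h_Z=h_X<\chi$, a contradiction. So $h_X\ge\chi$, and the pair is again transversal in entropy.

Now let $h<\chi$ and fix $0<\varepsilon<(\chi-h)/2$. We use Shannon's theorem for random walks [KV] and the law of large numbers. With high probability, $f_{\omega|n}$ belongs to a set of at most $2^{n(h+\varepsilon)}$ maps, each with determinant at most $2^{-n(\chi-\varepsilon)}$ in modulus. The union of their images of $D$ has area tending to zero and $\nu$-measure tending to one. So $\nu$ is singular. ∎

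*Proof of Corollary 3.2.* Take $p_i$ proportional to $|\det A_i|$. Then $h-\chi=\log\sum_i|\det A_i|>0$, so $\Lambda$ supports an absolutely continuous probability measure. ∎

*Proof of Corollary 3.3.* The proof of Theorem 3.1 shows that $h>\chi$ if and only if $h_Z>\chi$. The measure $\widehat\nu$ is the unique stationary measure on the compact space $D\times\mathsf P$, and the same ball $D$ works for all nearby systems. So the law of $(\omega_1,Z)$ depends weakly continuously on the non-degenerate pair $(\mathcal F,p)$. Mutual information is weakly lower semicontinuous and $\chi$ is continuous. Hence $h_Z>\chi$ is an open condition. ∎

## 8. Examples

Let $0<t\le1/2$, $0<r\le0.78$ and $v\in\mathbb R^2\setminus\{0\}$. Consider
$$A=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad f_1(x)=rAx,\qquad f_2(x)=rA^Tx+v,\qquad p=(\tfrac12,\tfrac12).$$
Since $\|A\|<1.281$, the maps are contractions, and they have different fixed points. The matrix $AA^T$ has determinant one and trace greater than two, so it is proximal. A line in a finite invariant family would be fixed by a power of $A$ and by a power of $A^T$, and no such line exists. So the system is non-degenerate, and $\chi=2\log(1/r)$.

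### 8.1. A sharp transition

For $t=2$ the matrices $A$ and $A^T$ generate a free semigroup. Hence they do so for every transcendental $t$, and then $h=1$.

By Theorem 3.1, for every transcendental $t\in(0,1/2)$, the measure $\nu$ is singular for all $r<2^{-1/2}$ and absolutely continuous for all $r\in(2^{-1/2},0.78]$. This holds however well $t$ is approximated by algebraic numbers.

### 8.2. A rational example and its neighbourhood

Take $t=1/2$, $r=3/4$ and $v=(1,0)$. If $w$ and $w'$ begin with different letters, then
$$f_w(0)-f_{w'}(0)\in\pm v+3\,\mathbb Z[\tfrac12]^2,$$
so this vector is non-zero. Cancelling a common prefix shows that distinct words of equal length give distinct maps. Thus $h=1>\log(16/9)=\chi$.

By Corollary 3.3, $\nu$ is absolutely continuous and $\Lambda$ has positive area for *all* parameters $(t,r,v)$ near this one.

## 9. Higher-dimensional applications

*Proof of Theorem 3.6.* By Theorems 3.4 and 3.5 it suffices to prove clustering.

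Suppose first that $h>\chi+h_{\rm lin}$. Put two words in the same class if they have the same matrix $A_w$ and their points $A_w^{-1}f_w(0)$ lie in the same cube of a grid whose cubes have diameter $2^{-\kappa n}$. Within a class, $f_v^{-1}f_w$ is a translation by at most $2^{-\kappa n}$. The point $A_w^{-1}f_w(0)$ lies in the ellipsoid $A_w^{-1}D\supset D$, which meets $O(2^{d\kappa n}/|\det A_w|)$ of the cubes. Hence
$$H(W)\le H(A_{\omega|n})+n\chi+d\kappa n+O(1).$$
The inequality (7.1) holds for this partition too, and it gives clustering for small $\kappa$.

Suppose next that $h>\chi+\sum_{j<k}(\chi_k-\chi_j)$, and use the net partition. With high probability, $f_{\omega|n}$ lies in the set of maps $x\mapsto Ax+t$ with $t\in D$ and $|\log s_j(A)+n\chi_j|\le\kappa n$ for all $j$.

A left Haar measure on the affine group is $|\det A|^{-1}dt\,dA$, where $dA$ is Haar measure on $GL_d(\mathbb R)$. In Cartan coordinates, with the logarithms of the singular values as variables, $dA$ has density $O(\prod_{j<k}s_j/s_k)$. So the unit neighbourhood of the set above has measure at most $2^{n(\chi+\sum_{j<k}(\chi_k-\chi_j)+O(\kappa))}$. The points of the net are centres of disjoint balls of measure $2^{-O(\kappa n)}$. Therefore
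$$H(W)\le n\Big(\chi+\sum_{j<k}(\chi_k-\chi_j)+O(\kappa)\Big)+o(n),$$
and (7.1) again gives clustering for small $\kappa$. ∎

**Corollary 9.1.** *If a non-degenerate IFS on $\mathbb R^d$ has no exact overlaps and*
$$\sum_{i=1}^N|\det A_i|\prod_{j<k}\frac{s_k(A_i)}{s_j(A_i)}>1,$$
*then its attractor has positive Lebesgue measure.*

*Proof.* The function
$$\Phi(A):=\prod_{j<k}\frac{s_j(A)}{s_k(A)}=|\det A|^{1-d}\prod_{k=1}^{d-1}\|{\textstyle\bigwedge^k}A\|^2$$
is submultiplicative. Hence $\sum_{j<k}(\chi_k-\chi_j)\le\sum_ip_i\log\Phi(A_i)$. Take $p_i$ proportional to $|\det A_i|/\Phi(A_i)$. Then $h=H(p)>\chi+\sum_ip_i\log\Phi(A_i)$, and Theorem 3.6 applies. ∎

## Appendix A. Fourier decay for coefficients of random matrix products

Let $M_n$ be as in Subsection 4.2. Estimates of the following kind are known for split groups from the work of Li [Li]. We prove the form needed here, following the strategy of [BD, Li].

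**Proposition A.1.** *There is $\beta_0>0$ such that for every $\beta\in(0,\beta_0)$ there is $c>0$ with the following property. For all large $n$, all unit vectors $\mathbf a,\mathbf b$ and all real $y$ with $2^{\beta n}\le|y|2^{\lambda n}\le2^{\beta_0n}$,*
$$\big|\mathbb E\,e\big(y\langle\mathbf a,M_n\mathbf b\rangle\big)\big|\le2^{-cn}.$$

We use Bourgain's theorem on multiplicative convolutions [Bo]. The version below follows from the main theorem of Orponen, de Saxcé and Shmerkin [OSS], because its hypothesis bounds the $s$-energies at scale $\delta$ by $O(\delta^{-\varepsilon_0}\log(1/\delta))$.

**Theorem A.2.** *For every $s\in(0,1)$ there are $k\ge2$ and $\varepsilon_0>0$ such that the following holds for all small $\delta>0$. Let $Y_1,\dots,Y_k$ be independent random variables in $[-1,1]$. Suppose that $\mathbb P(Y_j\in J)\le\delta^{-\varepsilon_0}|J|^s$ for every $j$ and every interval $J$ of length at least $\delta$. Then $|\mathbb E\,e(\delta^{-1}Y_1\cdots Y_k)|\le\delta^{\varepsilon_0}$.*

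**Lemma A.3.** *Uniformly in unit vectors $\mathbf a,\mathbf b$, in $y>0$ and in $\rho\ge2^{-\ell/3}$,*
$$\mathbb P\big(y\le|\langle\mathbf a,M_\ell\mathbf b\rangle|\le(1+\rho)y\big)=O(\rho^{\alpha/12}).$$

*Proof.* We may assume $\rho\le1$. Splitting the product in half, write the coefficient as $\langle U,V\rangle$ with $U$ and $V$ independent. Let $U',V'$ be independent copies. By two applications of the Cauchy–Schwarz inequality, the fourth power of the probability is at most the probability that
$$|\langle U,V\rangle|,\ |\langle U,V'\rangle|,\ |\langle U',V\rangle|,\ |\langle U',V'\rangle|$$
all lie in $[y,(1+\rho)y]$. On that event, the ratio of $|\langle U,V\rangle\langle U',V'\rangle|$ to $|\langle U,V'\rangle\langle U',V\rangle|$ lies between $(1+\rho)^{-2}$ and $(1+\rho)^2$.

This ratio is unchanged if we normalize the four vectors, which we now do. Then, for one choice of sign,
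$$|\langle W_\pm,V'\rangle|\le3\rho,\qquad\text{where }W_\pm:=\langle U,V\rangle U'\pm\langle U',V\rangle U.$$
Since $|W_\pm|\ge|\langle U,V\rangle|\,|U\wedge U'|$, one of the numbers
$$|\langle U,V\rangle|,\qquad|U\wedge U'|,\qquad|\langle W_\pm/|W_\pm|,V'\rangle|$$
is at most $(3\rho)^{1/3}$. By (4.2) and independence, each of these events has probability $O(\rho^{\alpha/3})$. For the second, test $U'$ against a unit vector orthogonal to $U$. ∎

*Proof of Proposition A.1.* Take $k$ and $\varepsilon_0$ from Theorem A.2 with $s=\alpha/12$, and set $\beta_0:=\Delta/(8k)$. Let $\varepsilon>0$ be small in terms of these constants and $\beta$. Factor
$$M_n=N_1S_1N_2\cdots S_{k-1}N_k$$
into independent blocks, each of length at least $n/(2k)$.

With overwhelming probability, each block of length $\ell$ has norm within a factor $2^{\varepsilon n}$ of $2^{\lambda\ell}$, and
$$S_j=\|S_j\|\big(\mathbf b_j\mathbf a_{j+1}^T+O(2^{-\Delta n/(2k)})\big)$$
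for unit vectors $\mathbf b_j,\mathbf a_{j+1}$ depending only on $S_j$. Put $\mathbf a_1:=\mathbf a$ and $\mathbf b_k:=\mathbf b$. On this event,
$$y\langle\mathbf a,M_n\mathbf b\rangle=y\prod_{j<k}\|S_j\|\prod_{j\le k}\langle\mathbf a_j,N_j\mathbf b_j\rangle+O\big(2^{(\beta_0+2k\varepsilon-\Delta/(2k))n}\big).$$
The error is exponentially small, so it suffices to treat the main term.

Condition on blocks $S_j$ with the properties above. Let $\ell_j$ be the length of $N_j$, and define
$$Y_j:=2^{-\lambda\ell_j-\varepsilon n}\langle\mathbf a_j,N_j\mathbf b_j\rangle.$$
These variables are independent. By Lemma 4.1, each satisfies $2^{-2\varepsilon n}\le|Y_j|\le1$ with overwhelming probability. Condition each of them on this event. Independence is preserved, and the expectation changes by an exponentially small amount.

The main term equals $\pm\delta^{-1}Y_1\cdots Y_k$, where
$$2^{\beta n}\le\delta^{-1}\le2^{(\beta_0+2k\varepsilon)n}\le2^{n/(6k)}.$$
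In particular $\delta\ge2^{-\ell_j/3}$. For an interval $J$ with $|J|\ge\delta$, Lemma A.3 gives
$$\mathbb P(Y_j\in J)=O\big((2^{2\varepsilon n}|J|)^s\big)\le\delta^{-\varepsilon_0}|J|^s,$$
provided that $2\varepsilon<\beta\varepsilon_0$ and $n$ is large. Theorem A.2 bounds the conditional expectation in modulus by $\delta^{\varepsilon_0}\le2^{-\beta\varepsilon_0n}$. ∎
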